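\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{Affine groups which are superrigid for measure equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\UU}{{\mathbb U}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\pr}{{\mathsf P}}
\newcommand{\G}{\Gamma}
\newcommand{\p}{\varphi}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1.}}

\begin{document}
\begin{abstract}
Every countable group measure equivalent to $\Z^n\rtimes\SL(n,\Z)$,
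$n\ge2$, is virtually isomorphic to it, and the same holds for
$\Z^2\rtimes\G$ with $\G\le\SL(2,\Z)$ non-amenable.
We obtain this by applying Ozawa's map from the Higson corona
to projective space at the critical scale of a cocycle.
\end{abstract}
\maketitle

\section{Introduction}
Let $\G$ be a subgroup of $\SL(n,\Z)$, and regard $\Z^n\rtimes\G$ as a
group of affine transformations of $\R^n$. Two countable groups are
\emph{measure equivalent} if they have a \emph{coupling}, i.e., commuting
measure-preserving actions on a non-zero standard measure space, each with
a fundamental domain of finite measure. This is the case if they are
\emph{virtually isomorphic}, i.e., isomorphic up to finite index subgroups
and finite kernels. A group is \emph{superrigid} if it is virtually
isomorphic to every group measure equivalent to it.
The following theorem determines the measure equivalence class of
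$\Z^n\rtimes\SL(n,\Z)$, which to our knowledge was open for every $n\ge2$.

\begin{thm*}
Let $n\ge2$, let $\G\le\SL(n,\Z)$ be Zariski dense in $\SL_n$, and let $H$ be
a countable group measure equivalent to $G=\Z^n\rtimes\G$.
\begin{enumerate}
\item[(i)] There are finite index subgroups $H_1\le H$ and
$N_1\rtimes\G_1\le G$, and a finite normal subgroup $F$ of $H_1$, such that
$H_1/F$ is an extension of $\G_1$ by the $\G_1$-module $N_1$.
\item[(ii)] If $\G$ is virtually free, or has finite index in $\SL(n,\Z)$,
then $H$ is virtually isomorphic to $G$.
\end{enumerate}
\end{thm*}

For $n=2$, part (ii) covers all non-amenable $\G$. For the groups not
covered by (ii), we make no claim about the class of the extension.
Still, (i) implies that $\Z^n\rtimes\G$ and $\Z^d\rtimes\Lambda$, with $\G$
and $\Lambda$ Zariski dense, are measure equivalent if and only if $n=d$ and
$\G$ is commensurable with a $\GL(n,\Q)$-conjugate of $\Lambda$. For instance,
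$\left[\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right]$ and
$\left[\begin{smallmatrix}1&0\\k&1\end{smallmatrix}\right]$ generate a free
group of rank two for $k=2$ and for $k=3$, and the two resulting groups
$\Z^2\rtimes\mathbb F_2$ are not measure equivalent.

The closest earlier results are those of Zimmer and Furman.
Zimmer \cite{zi81} showed that orbit equivalence of actions of connected Lie
groups remembers the quotient by the amenable radical when that quotient has
higher rank; his theorem says nothing about the radical. Furman \cite{fu}
showed that the groups measure equivalent to $\SL(n,\Z)$, $n\ge3$, are
virtually the lattices of $\SL(n,\R)$. The groups measure equivalent to
$\Z^2\rtimes\SL(2,\Z)$ were known to be bi-exact \cite{oz,sa}.
Superrigid groups include most mapping class groups \cite{ki},
$\mathrm{Out}(\mathbb F_n)$ for $n\ge3$ \cite{gh} and most generalized Higman
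groups \cite{hh}, but we know of no earlier example with an infinite amenable
normal subgroup. Note that all infinite amenable groups are measure equivalent
\cite{ow}, and that the class of $\mathbb F_2$ is also very large \cite{ga}.
See \cite{gp} for the recent classification of the Baumslag--Solitar groups,
which are one-dimensional relatives of our examples.

The proof starts from the idea of Ozawa \cite{oz} that the direction of a
long vector is insensitive to bounded translations, so that the Higson corona
of $\Z^2$ maps equivariantly to the projective line. (Related uses of
projective space appear in \cite{bu,io}.) We replace bounded translations by
all translations below a given scale. A cocycle which exceeds that scale only
with small probability then produces an equivariant direction, unless it never
exceeds it. This zero-one law allows us to rescale a cocycle and pass to a
limit without any integrability assumption. Equivariant directions are
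excluded by the following condition, in which $\PP$ is the projective space
of $\R^n$.

\begin{defn}
Let $\G$ act on a probability space $Y$ preserving the measure. A cocycle
$\delta\colon\G\times Y\to\SL(n,\Z)$ is \emph{non-elementary} if the skew
product $Y\times_\delta\PP$ carries no non-zero finite invariant measure whose
projection to $Y$ is absolutely continuous.
\end{defn}

From now on, $V=\R^n$ with the sup norm, $N=\Z^n$, $S=\SL(n,\R)$, and $\G$ and
$G$ are as in Theorem. Let $G$ act on a standard probability space $(X,\mu)$
preserving the measure, and let $x\mapsto y\in Y$ be the map to the space of
ergodic components of $N$. If a cocycle $c\colon G\times X\to N\rtimes\SL(n,\Z)$
satisfies $c(N\times X)\subset N$, then its linear part descends to a cocycle
$\delta\colon\G\times Y\to\SL(n,\Z)$.

\begin{prop*}
If $\delta$ is non-elementary, then there are measurable maps
$L\colon Y\to\mathrm{End}(V)$ and $\phi\colon X\to V$ such that, for $m\in N$
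and $g\in\G$,
\[
c(m,x)=L(y)m+\phi(m\cdot x)-\phi(x),\qquad L(g\cdot y)g=\delta(g,y)L(y).
\]
\end{prop*}

\section{Proof of Proposition}
We use the following form of Borel's density theorem \cite{fb,sh}.
\begin{itemize}
\item[(B)] If $S$ acts algebraically on a real variety, then every
$\G$-invariant probability measure is concentrated on the fixed points of $S$.
\end{itemize}
In particular, $\G$ preserves no probability measure on the projective space
of $V^*$. Hence $(G,N)$ has relative property (T) by Proposition 7 in \cite{bu}.

A family of measurable functions is \emph{tight} if it is bounded in
probability. The next lemma goes back to Moore and Schmidt \cite{ms}.

\begin{lem}\label{ms}
Let a second countable locally compact group $A$ act on a probability space
$(X,\mu)$ preserving the measure, and let $\beta\colon A\times X\to\R^d$ be a
cocycle.
\begin{enumerate}
\item[(a)] If $\{\beta(a,\cdot)\}_a$ is tight, then $\beta$ is a coboundary.
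For an ergodic action, it suffices that $\inf_a\mu(|\beta(a,\cdot)|\le r)>0$
for some $r$.
\item[(b)] If $(\mu\times\mu)(|\beta(a,x)-\beta(a,x')|>r)\le1/4$ for all $a$,
then there is $q\colon A\to\R^d$ with $\mu(|\beta(a,\cdot)-q(a)|>r)\le1/4$ and
$|q(aa')-q(a)-q(a')|\le3r$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $A$ act on $X\times\R^d$ by the skew product, and let $B$ be the ball of
radius $2r$. The vector $\xi$ of least norm in the closed convex hull of the
orbit of $1_{X\times B}$ in $L^2$ is invariant and non-zero. On the invariant
set where $\xi(x,\cdot)\ne0$, the coordinatewise least median of
$|\xi(x,v)|^2dv$ is a transfer function. In the tight case, exhaust $X$ by such
sets.

(b) Take $q(a)=\beta(a,x')$ for a suitable $x'$. The last inequality follows
from the cocycle identity, since three sets of measure at least $3/4$ intersect.
\end{proof}

If $A$ is discrete and amenable, then averaging with an invariant mean shows
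that $q$ is at bounded distance from a homomorphism.

\step{Step 1: the critical scale}
Write $\mu=\int\mu_y$, and let $Z=X\times_YX$ with the fiber measures
$\zeta_y=\mu_y\times\mu_y$. The group $N^2\rtimes\G$ acts on $Z$, and we let $N$
act diagonally. For $z=(x,x')$, put $b(m,z)=c(m,x)-c(m,x')$. By the cocycle
identity, for $g\in\G$ and $w\in N^2$ there are measurable
$t_g,t_w\colon Z\to V$ such that
\begin{align}
b(m+m',z)&=b(m,m'\cdot z)+b(m',z),\label{e1}\\
b(gm,g\cdot z)&=\delta(g,y)b(m,z)+t_g(m\cdot z)-t_g(z),\label{e2}\\
b(m,w\cdot z)&=b(m,z)+t_w(m\cdot z)-t_w(z).\label{e3}
\end{align}
Let $Y_0$ be the set of $y$ for which $\{b(m,\cdot)\}_m$ is tight with respect
to $\zeta_y$. It is $\G$-invariant by \eqref{e2}.
If $\sup_m\zeta_y(|b(m)|>r)\le1/4$ for some $r$, then Lemma \ref{ms} and the
ergodicity of $\mu_y$ show that, on this component, $c|_N$ is the sum of a linear
map $L(y)$ and a coboundary. In particular $y\in Y_0$. Moreover, $L(y)m$ is the
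limit in probability of $c(jm,\cdot)/j$. So $L$ is measurable on $Y_0$, and the
analogue of \eqref{e2} for $c$ gives $L(g\cdot y)g=\delta(g,y)L(y)$.
If $Y_0$ is conull, then $c-L$ is tight on $X$, and Lemma \ref{ms} provides $\phi$.

We therefore restrict to the complement of $Y_0$, assume that $Y_0$ is empty,
and seek a contradiction. Put $\eta=1/(n+2)$ and $B_k=\{m\in N:|m|\le k\}$.
Let $r_k(y)$ be the least positive integer $r$ such that
\[
\frac1{|B_k|}\sum_{m\in B_k}\zeta_y(|b(m)|>r)\le2^{-n-1}\eta,
\]
and put $s_k=2r_k$. For $m\in B_k$, we average the identity
$b(m,m'\cdot z)=b(m+m',z)-b(m',z)$ over $m'\in B_k\cap(B_k-m)$, a set of size at
least $2^{-n}|B_k|$. This gives
\begin{equation}\label{e4}
\zeta_y(|b(m)|>s_k(y))\le\eta\qquad(m\in B_k).
\end{equation}
Since $Y_0$ is empty, $s_k(y)\to\infty$ a.e.

\step{Step 2: the ultrapower and the zero-one law}
Fix a free ultrafilter $\omega$, and let $\bZ\to\bY$ be the ultrapowers of
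$Z\to Y$ with their Loeb measures (see \cite{ckt}). We denote their points by
$z=(z_k)$ and $y=(y_k)$, the measure by $\pr$, and the conditional probability
given $\bY$ by $\pr_y$. Every measurable set agrees a.e.\ with an ultraproduct
$[A_k]$, and $\pr_y([A_k])=\lim_\omega\zeta_{y_k}(A_k)$.
For sequences $v$ and $r$, we write $v=O(r)$ or $v=o(r)$ if
$\lim_\omega|v_k|/|r_k|$ is finite or zero, respectively.

Let $\VV$ be the group of sequences $m=(m_k)$ in $N$ with
$\sup|m_k|/k<\infty$. The map $m\mapsto\bar m=\lim_\omega m_k/k$ is a
homomorphism onto $V$; let $\VV_0$ be its kernel. The group $\VV$ acts on $\bZ$
and preserves the conditional probabilities. We write $b(m,z)=(b(m_k,z_k))$ and
$s(y)=(s_k(y_k))$, and $\delta(g,y)$ for the value taken by $\delta(g,y_k)$ for
$\omega$-most $k$, which exists a.e. Almost everywhere, $1=o(s(y))$ and the last
two terms of \eqref{e2} and \eqref{e3} are $O(1)$. We record three facts.

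\begin{itemize}
\item[(M)] For every non-null $A\subset\bY$, there is $m\in\VV$ such that
$b(m,z)\ne o(s(y))$ on a non-null set lying over $A$.
\item[(E)] Every $N^2\rtimes\G$-invariant function on $\bZ$ is a function on
$\bY$.
\item[(H)] There is no $\delta$-equivariant map from a non-null invariant subset
of $\bZ$ to $\Prob(\PP)$.
\end{itemize}
For (M), write $A=[A_k]$ and choose $m_k\in B_k$ by averaging, using the
minimality of $r_k$. For (E), relative property (T), applied to each copy of $N$,
shows that an asymptotically invariant sequence of subsets of $Z$ is
asymptotically $Y$-measurable. For (H), take the conditional expectation onto
$L^\infty(Y)\subset L^\infty(\bZ)$ and use that $\delta$ is non-elementary.

Consider the following groups of sequences in $V$:
\[
Q^O_y=\bigcap_{h\in\G}\{v:v=O(s(h\cdot y))\},\qquad
Q^o_y=\bigcap_{h\in\G}\{v:v=o(s(h\cdot y))\}.
\]
Each of them depends only on the orbit of $y$, is $\GL(V)$-invariant, and
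contains the bounded sequences. If $Q$ is one of them, $v\notin Q$ and
$v'\in Q$, then $v'=o(v)$. Hence \emph{the direction
$\lim_\omega[v_k]\in\PP$ depends only on the non-zero coset $v+Q$}.
This is our form of Ozawa's map. We combine it with a convexity argument of the
kind used in \cite{po}.

\begin{lem}\label{zo}
Let $(\UU,Q)$ be $(\VV,Q^O)$ or $(\VV_0,Q^o)$. Suppose there is $\varepsilon<1$
such that $\pr_y(b(m)\notin Q_y)\le\varepsilon$ a.e.\ for every $m\in\UU$.
Then $b(m,z)\in Q_y$ a.e.\ for every $m\in\UU$.
\end{lem}
\begin{proof}
Let $\mathcal H$ be the Hilbert space spanned by the symbols $\p[f]$, where
$\p\in L^\infty(\bZ)$ and $f$ is a sequence of measurable maps $Z\to V$, with
\[
\langle\p[f],\p'[f']\rangle=\int_{\{f(z)-f'(z)\in Q_y\}}\p\overline{\p'}\,d\pr.
\]
By \eqref{e1} and \eqref{e2}, the rules
\[
(mf)(m\cdot z)=f(z)+b(m,z),\qquad(gf)(g\cdot z)=\delta(g,y)f(z),
\]
together with the translation of $\p$, define a unitary representation of
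$\UU\rtimes\G$. The vector $[0]$ is $\G$-invariant. So the vector $\xi$ of least
norm in the closed convex hull of $\UU[0]$ is $\UU\rtimes\G$-invariant.

Let $\psi\in C(\PP)$ act on $\p[f]$ by multiplying $\p(z)$ by the value of $\psi$
at the direction of $f(z)$ if $f(z)\notin Q_y$, and by zero otherwise. This is a
well-defined representation of $C(\PP)$, by the observation preceding the lemma.
It commutes with $L^\infty(Y)$, and the pair is covariant for the skew product
action of $\G$ on $Y\times_\delta\PP$. Hence $\xi$ defines a finite invariant
measure on $Y\times_\delta\PP$ with absolutely continuous projection, which must
vanish. This means that $\xi=\p[0]$ for some $\p\in L^2(\bZ)$.

The function $\p$ is a limit of convex combinations of translates, by elements of
$\UU$, of the indicator functions of the sets $\{b(m)\in Q_y\}$. So $\p\ge0$, and
its conditional expectation on $\bY$ is at least $1-\varepsilon$. Since $\xi$ is
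$\UU$-invariant, $b(m,z)\in Q_y$ a.e.\ on $\{\p>0\}$ for every $m\in\UU$.
The largest set with this property in the measure algebra is
$N^2\rtimes\G$-invariant by \eqref{e2} and \eqref{e3}. By (E) it comes from $\bY$.
As it contains $\{\p>0\}$, it is conull.
\end{proof}

\step{Step 3: the scale is invariant}
Some $g\in\G$ has an eigenvalue off the unit circle, since otherwise $\G$ would
have only finitely many traces. The subspaces
$E^\pm=\{v:g^{\pm j}v\to0\text{ as }j\to\infty\}$ are then both non-zero.
For each choice of signs, the condition $\sum_{i=1}^n\gamma_iE^{\pm}=V$ defines a
non-empty Zariski open set of $(\gamma_1,\dots,\gamma_n)\in S^n$. We choose
$\gamma_i\in\G$ satisfying all these conditions, and put
$g_i=\gamma_ig\gamma_i^{-1}$ and $E_i^\pm=\gamma_iE^\pm$.

For a.e.\ $y$, we have $s(g_i^j\cdot y)=O(s(y))$ for infinitely many $j\in\Z$.
Indeed, where this fails, the terms of least order in the sequence
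$(s(g_i^j\cdot y))_j$ form a finite non-empty set. Selecting the first of them
gives a wandering set, which is null by Poincar\'e recurrence. We can thus choose
measurably a sign $\sigma_i(y)$ such that infinitely many of these $j$ have that
sign.

If $\bar m\in E_i^\sigma$, then $|g_i^j\bar m|<1$ for all large $j$ of sign
$\sigma$. By \eqref{e4} at $g_i^j\cdot y$ and \eqref{e2}, it follows that
$\pr_y(b(m)\ne O(s(y)))\le\eta$ a.e.\ on $\{\sigma_i=\sigma\}$. For each choice of
signs, every $m\in\VV$ is a sum of $n$ elements $m^{(i)}$ whose limits lie in
$E_i^{\sigma_i}$. So \eqref{e1} gives
\[
\pr_y(b(m)\ne O(s(y)))\le n\eta\quad\text{a.e.,}\qquad m\in\VV.
\]
By \eqref{e2}, the same holds with $s(h\cdot y)$ in place of $s(y)$, for each
$h\in\G$. The groups whose intersection is $Q^O_y$ form a countable chain, so
$\pr_y(b(m)\notin Q^O_y)\le n\eta<1$. By Lemma \ref{zo}, $b(m,z)\in Q_y^O$ a.e.
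Now (M) rules out $s(h\cdot y)=o(s(y))$ on a non-null set, for every $h$.
Therefore the limits
\[
\lambda(h,y)=\lim_\omega\frac{s_k(y_k)}{s_k(h\cdot y_k)}\in(0,\infty),\qquad
\bar b(m,z)=\lim_\omega\frac{b(m_k,z_k)}{s_k(y_k)}\in V
\]
exist a.e. The cocycle $\bar b$ satisfies \eqref{e1}, and with
$\delta'=\lambda\delta$ we have
\begin{equation}\label{e5}
\bar b(hm,h\cdot z)=\delta'(h,y)\bar b(m,z),\qquad
\bar b(m,w\cdot z)=\bar b(m,z)
\end{equation}
for $h\in\G$ and $w\in N^2$.

\step{Step 4: continuity}
The set $C(y)=\{v:|\delta'(h,y)v|\le1\text{ for all }h\in\G\}$ is compact, convex,
symmetric and $\delta'$-equivariant. Where it is non-zero, its normalized Lebesgue
measure (in its span) projects to an equivariant measure on $\PP$. So $C(y)=\{0\}$
a.e.\ by (H). By duality and Carath\'eodory's theorem, every $\theta\in V^*$ is a
convex combination of $n+1$ functionals of the form $\theta'\circ\delta'(h,y)$ with
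$\|\theta'\|\le1$.

Let $m\in\VV_0$, and let $\nu_y$ be the conditional law of $\bar b(m)$. By
\eqref{e4} and \eqref{e5}, $\nu_y(|\delta'(h,y)v|>1)\le\eta$ for all $h$. Hence
$\nu_y(|\theta(v)|>1)\le(n+1)\eta$ for all $\theta\in V^*$. Letting $\theta$ tend to
infinity in a generic direction, we get $\nu_y(v\ne0)\le(n+1)\eta<1$.
By Lemma \ref{zo}, $\bar b(m)=0$.

It follows from \eqref{e1} that, for $m\in\VV$, the function $\bar b(m)$ is
$\VV_0$-invariant and depends only on $v=\bar m$. We denote it by $\bar b(v)$.
Moreover, $\bar b(v)\to0$ in probability as $v\to0$, since otherwise a diagonal
sequence would give $m\in\VV_0$ with $\bar b(m)\ne0$.

\step{Step 5: linearity}
The group $V=\VV/\VV_0$ acts on the $\VV_0$-invariant functions on $\bZ$.
Put $\Delta_vf(z)=f(v\cdot z)-f(z)$. By \eqref{e1},
$\Delta_w\bar b(v)=\Delta_v\bar b(w)$ for $v,w\in V$.

Fix $i$. Let $W^\pm(y)$ be the smallest measurable field of subspaces of $V$ which
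contains $\bar b(v,z)$ a.e.\ for every $v\in E_i^\pm$. It is spanned by the supports
of the conditional laws of countably many of these functions, and
$\delta'(g_i,y)W^\pm(y)=W^\pm(g_i\cdot y)$. For $v\in E_i^\pm$, we have
\[
\delta'(g_i^{\pm j},y)\bar b(v,z)=\bar b(g_i^{\pm j}v,g_i^{\pm j}\cdot z)\to0
\]
in probability as $j\to\infty$. Passing to a.e.\ convergent subsequences, we see
that the norm of $\delta'(g_i^{\pm j},y)$ on $W^\pm(y)$ tends to zero in probability.
Since $\delta'(g_i^{-j},g_i^j\cdot y)\delta'(g_i^j,y)=1$, this forces
$W^+\cap W^-=0$. For $v\in E_i^+$ and $w\in E_i^-$, the function
$\Delta_w\bar b(v)=\Delta_v\bar b(w)$ takes values in $W^+\cap W^-$, so it vanishes.

Thus every $\bar b(u)$, $u\in V$, belongs to the class $\mathcal D$ of
$\VV_0$-invariant functions $f$ with
\[
\Delta_v\Delta_wf=0\qquad(v\in E_i^+,\ w\in E_i^-,\ 1\le i\le n).
\]
Call $i$ \emph{bad} for $f$ if $f$ is invariant under neither $E_i^+$ nor $E_i^-$.
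A function with no bad index is $V$-invariant, by the choice of the $\gamma_i$.
Suppose that $f\in\mathcal D$ has the least positive number of bad indices, and let
$i$ be one of them. For $v\in E_i^+$, the function $\Delta_vf\in\mathcal D$ has fewer
bad indices, so it is $V$-invariant. Then $f(jv\cdot z)=f(z)+j\Delta_vf(z)$ for all
$j$. The left sides all have the same law, so $\Delta_vf=0$, and $i$ is not bad.
Hence all functions in $\mathcal D$ are $V$-invariant.

Consequently, $\bar b(v)$ is additive in $v$. By continuity,
$\bar b(v,z)=\ell(z)v$ for a measurable $\ell\colon\bZ\to\mathrm{End}(V)$.

\step{Step 6: the contradiction}
By \eqref{e5}, $\ell$ is $N^2$-invariant and $\ell(h\cdot z)h=\delta'(h,y)\ell(z)$.
Applying (B) to the law of $\ker\ell$, we see that $\ell(z)$ is zero or invertible.
Let $\kappa_y$ be the conditional law of $D=|\det\ell|$. Since
$D(h\cdot z)=\lambda(h,y)^nD(z)$, the function $z\mapsto\kappa_y([0,D(z)])$ is
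$N^2\rtimes\G$-invariant. By (E), it is a function of $y$, which is possible only if
$\kappa_y$ is a point mass.

On the other hand, the conditional law of $\ell$ is a limit of laws of differences
of two independent identically distributed variables. Its Fourier transform is
therefore non-negative, and so its support contains $0$. Thus $D=0$ and $\ell=0$
a.e. This contradicts (M).
\hspace*{\fill}$\Box$

\section{Proof of Theorem}
Passing to a subgroup of finite index, we assume that $\G$ is torsion-free.
We write $\lin$ for the linear part of an element of the group $\Aff(V)$ of
invertible affine maps.

Let $\Omega$ be a coupling of $G$ and $H$, and let $X$ be a fundamental domain for
$G$, with its measure normalized. The formula $h\cdot x=\alpha(h,x)hx\in X$ defines a
measure-preserving action of $H$ on $X$ and a cocycle $\alpha\colon H\times X\to G$.
We use two standard facts.
\begin{itemize}
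\item[(C1)] $\alpha(h,\cdot)\to\infty$ in probability as $h\to\infty$.
\item[(C2)] If $W$ is a Borel $G$-space and there is an $\alpha$-equivariant map from
a non-null invariant subset of $X$ to $W$ or to $\Prob(W)$, then $W$ has a
$G$-invariant probability measure.
\end{itemize}
The first holds because $H$ has a fundamental domain in $\Omega$. For the second,
extend the map $G$-equivariantly to an $H$-invariant map, and integrate over
$\Omega/H$.

The following lemma is needed only for lattices with $n\ge3$.

\begin{lem}\label{coh}
Let $n\ge3$, let $\G$ have finite index in $\SL(n,\Z)$, and let it act on a
probability space $Y$ preserving the measure. If $\tau\colon\G\times Y\to V$ is
measurable and $\tau(gg',y)=\tau(g,g'\cdot y)+g\tau(g',y)$, then
$\tau(g,y)=\psi(g\cdot y)-g\psi(y)$ for a measurable $\psi\colon Y\to V$.
\end{lem}
\begin{proof}
We seek an invariant section of the affine bundle $Y\times V$ defined by $\tau$.
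It suffices to find one for the induced $S$-bundle over the probability space
$W=(S\times Y)/\G$, whose linear part is $W\times V$ with the diagonal action.
So we must show that every continuous cocycle $\tau\colon S\to L^0(W,V)$ is a
coboundary. Let $I\subset L^0(W,\R)$ be the space of $S$-invariant functions.

$(*)$ If $f\in L^0(W,\R)$ and $pf-f\in I$ for all $p$ in a closed non-compact
subgroup, then $f\in I$. Indeed, $p\mapsto pf-f$ is a tight homomorphism, hence zero,
and Moore's ergodicity theorem applies.

For $0\ne\theta\in V^*$, the stabilizer $P_\theta\cong\R^{n-1}\rtimes\SL(n-1,\R)$ has
property (T) relative to its radical $U$. The restriction of $\theta\tau$ to
$P_\theta$ is a real cocycle. Applying relative property (T) to the representations
on $L^2(W)$ twisted by $e^{it\theta\tau}$, as $t\to0$, we see that $\theta\tau$ is tight
on $U$. By Lemma \ref{ms}, it agrees on $U$ with the coboundary of some $f_\theta$.
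Since $U$ is normal and non-compact,
\[
\theta\tau(p)\equiv pf_\theta-f_\theta\pmod I\qquad(p\in P_\theta).
\]
The groups $P_\theta\cap P_{\theta'}$ are non-compact, so $(*)$ shows that $f_\theta$
is linear in $\theta$ modulo $I$. Subtracting a coboundary, we may assume that
$\theta\tau(P_\theta)\subset I$ for all $\theta$.

Let $g\in S$, and put $\theta'=\theta g^{-1}$. For $p\in P_\theta$, we apply $\theta'$ to
\[
\tau(gpg^{-1})=\tau(g)+g\tau(p)-gpg^{-1}\tau(g),
\]
and find that $\theta'\tau(g)$ is $P_{\theta'}$-invariant modulo $I$. By $(*)$, $\tau$
takes values in $I\otimes V$. Subtracting another coboundary, we arrange that
$\tau(a)=0$ for one diagonal matrix $a$ without eigenvalue $1$. Whenever $\tau$
vanishes at such a matrix, it vanishes on its centralizer. So $\tau$ vanishes on all
diagonal matrices, then on all elementary matrices (as $n\ge3$), and hence on $S$.
\end{proof}

\begin{lem}\label{self}
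For every coupling $\Sigma$ of $G$ with itself, there is a measurable map
$T\colon\Sigma\to\Aff(V)$ such that the identity
\begin{equation}\label{e6}
T((g_1,g_2)\sigma)=g_1T(\sigma)g_2^{-1}
\end{equation}
holds for $g_1,g_2\in N$, and holds for the linear parts for all $g_1,g_2\in G$.
If $n\ge3$ and $\G$ has finite index in $\SL(n,\Z)$, then $T$ can be chosen to satisfy
\eqref{e6} for all $g_1,g_2\in G$.
\end{lem}
\begin{proof}
Let $X$ be a fundamental domain for the first copy of $G$, let
$c\colon G\times X\to G$ be the cocycle of the second copy, and put $\delta=\lin\,c$.

We first trivialize $\delta$ on $N$, in the manner of Zimmer \cite{zi81}.
Since $N$ is amenable, there is a map $\nu\colon X\to\Prob(\PP)$ with
$\nu(m\cdot x)=\delta(m,x)\nu(x)$ for $m\in N$. The maps
$\nu_g(x)=\delta(g,x)^{-1}\nu(g\cdot x)$, $g\in G$, have the same property.
Recall that $S$ acts on $\Prob(\PP^k)$ with locally closed orbits and real algebraic
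stabilizers \cite[\S3.2]{zi84}. Let $A(x)\subsetneq S$ be the common stabilizer of all
$\nu_g(x)$. Then $A(g\cdot x)=\delta(g,x)A(x)\delta(g,x)^{-1}$. By (C2) and (B), the Lie
algebra of $A(x)$ is an ideal, so $A(x)$ is finite.

Enumerate $G$, and let $k(x)$ be the least $k$ for which the product of the first $k$
measures $\nu_g(x)$ has finite stabilizer. It exists by the descending chain condition,
and it is $N$-invariant. The torsion-free discrete group $\G$ acts freely and with
locally closed orbits on the measures in $\Prob(\PP^k)$ having finite stabilizer. So
this set admits a Borel equivariant map to $\G$, and $\delta|_N$ is a coboundary in
$\G$. After changing $X$, we have $c(N\times X)\subset N$.

The cocycle $\delta$ is non-elementary by (C2) and (B). Take $L$ and $\phi$ from
Proposition. By (B), $L(y)$ is zero or invertible, and (C1) excludes the first case.
Put $T(x)v=L(y)v+\phi(x)$. The cocycle
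\[
c'(g,x)=T(g\cdot x)^{-1}c(g,x)T(x)
\]
has linear part $\lin\,g$, and $c'(m,x)=m$ for $m\in N$. Extending $T$ from $X$ to
$\Sigma$ by equivariance under the first copy of $G$, we obtain the first assertion.

For $g\in\G$, we have $c'(g,x)v=gv+\tau(g,y)$, where $\tau$ is $N$-invariant by the
cocycle identity. In the situation of Lemma \ref{coh}, we replace $T(x)$ by
$v\mapsto T(x)(v+\psi(y))$. Then $c'(g,x)=g$ for all $g\in G$, which gives \eqref{e6}.
\end{proof}

\step{Step 1: a linear representation of $H$}
We follow Furman's method \cite{fu}; see also \cite{bfs}. We may assume that $\Omega$
is ergodic. Lemma \ref{self}, applied to $(\Omega\times\Omega)/H$, gives an
$H$-invariant map $T$ on $\Omega^2$. On $\Omega^3$, put $T_{ij}=T(\omega_i,\omega_j)$,
$L_{ij}=\lin\,T_{ij}$ and
\[
K=T_{12}T_{23}T_{13}^{-1}.
\]
Denote by $N_{(i)}$ the copy of $N$ acting on $\omega_i$. Then $K$ is defined on
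$\Xi=\Omega^3/(H\times N_{(2)}\times N_{(3)})$, and $N_{(1)}$ acts on $K$ by conjugation.
The group $\G\times\G$ has a fundamental domain of finite measure in $\Xi$, and
$(L_{12},L_{13})$ is an equivariant map to $\GL(V)^2$, where this group acts properly.
So the preimages of compact sets are $N_{(1)}$-invariant sets of finite measure which
exhaust $\Xi$. Conjugation by $m$ adds $(1-\lin K)m$ to the translation part of $K$.
By Poincar\'e recurrence, $\lin K=1$, that is, $L_{12}L_{23}=L_{13}$.

Fix a generic $\omega_3$, and put $\Phi(\omega)=\lin\,T(\omega,\omega_3)$. Then
$L_{12}=\Phi(\omega_1)\Phi(\omega_2)^{-1}$. Since $L_{12}$ is $H$-invariant,
$\rho(h)=\Phi(h\omega)^{-1}\Phi(\omega)$ is essentially independent of $\omega$. Thus
$\rho\colon H\to\GL(V)$ is a homomorphism, and
\begin{equation}\label{e7}
\Phi(gh\omega)=(\lin\,g)\Phi(\omega)\rho(h)^{-1}\qquad(g\in G,\ h\in H).
\end{equation}
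As $\Omega/G$ has finite measure, $\det\rho=\pm1$, and then $|\det\Phi|$ is constant.
We replace $H$ by the kernel of $\det\rho$ and $\Omega$ by a level set of $\det\Phi$,
which is again an ergodic coupling. After multiplying $\Phi$ on the right by a
constant and conjugating $\rho$, both take values in $S$.

Put $\Lambda=\rho(H)$ and $H_0=\ker\rho$. By \eqref{e7}, $\Phi$ induces a
$\Lambda$-invariant probability measure $\nu$ on $\G\backslash S$ and a $\G$-invariant
probability measure on $S/A$, for every closed subgroup $A\supset\Lambda$. By (B),
$\Lambda$ is Zariski dense. Hence it is discrete or dense in $S$.

Suppose it is dense. Then $\nu$ is $S$-invariant, and $\Phi$ makes $\Omega/N$ a
relatively measure-preserving extension of the $H$-space $S$ with Haar measure. The
action of $H$ on $\Omega/N$ is amenable, because $H$ has a fundamental domain in
$\Omega$ and $N$ is amenable. Averaging over the fibers shows that its action on $S$ is
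amenable too. But a countable dense subgroup of a non-solvable connected Lie group
never acts amenably on it by translations \cite{zi87}. So $\Lambda$ is discrete.

If $H_0$ were finite, then the preimages of compact sets under $\Phi$ would have finite
measure. They are $N$-invariant, and so would be null. Hence $H_0$ is infinite.

\step{Step 2: the kernel}
Choose the fundamental domain $X$ so that $\Phi(X)$ lies in a Borel transversal for
$\G\backslash S$. For $h\in H_0$, \eqref{e7} then gives $\alpha(h,x)\in N$ and
$\Phi(h\cdot x)=\Phi(x)$. So $\beta(h,x)=\Phi(x)^{-1}\alpha(h,x)\in V$ is a cocycle of
$H_0$. Taking translation parts in
\[
T(h\cdot x,h\cdot x')=\alpha(h,x)T(x,x')\alpha(h,x')^{-1}\qquad(h\in H_0),
\]
we see that $\beta(h,x)-\beta(h,x')$ is a coboundary on $X\times X$.
By Lemma \ref{ms}(b), there is a quasi-homomorphism $q\colon H_0\to V$ such that
$\beta-q$ is tight. It is proper by (C1). As it is bounded on commutators, $H_0$ has only
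finitely many commutators, and so its commutator subgroup is finite. In particular $H_0$
is amenable, and we may take $q$ to be a homomorphism.

For fixed $k\in H$, the cocycle identity and \eqref{e7} show that the family
\[
\beta(khk^{-1},k\cdot x)-\rho(k)\beta(h,x),\qquad h\in H_0,
\]
is tight. So the homomorphism $h\mapsto q(khk^{-1})-\rho(k)q(h)$ is bounded, and hence
zero. Therefore $F=\ker q$ is a finite normal subgroup of $H$, and $N_1=q(H_0)$ is an
infinite discrete $\Lambda$-invariant subgroup of $V$. It is a lattice, since $\Lambda$
is irreducible. We have obtained an extension
\[
1\to N_1\to H/F\to\Lambda\to1,
\]
in which $\Lambda$ acts linearly on $N_1$.

\step{Step 3: commensurability}
Benoist and Quint \cite{bq} proved that a non-atomic probability measure on
$\SL(n,\Z)\backslash S$ which is invariant under a Zariski dense subgroup is the Haar
measure. The image of the ergodic measure $\nu$ in this space is thus atomic or Haar.

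In the atomic case, $\Phi$ takes values in a single double coset $\G p\Lambda$. The
transitive sets $\G\backslash\G p\Lambda$ and $\G p\Lambda/\Lambda$ carry invariant
probability measures, so they are finite. Hence $p\Lambda p^{-1}$ is commensurable with
$\G$. The intersection of these two groups spans $M_n(\Q)$ and preserves both $\Z^n$ and
$pN_1$. So a scalar multiple of $pN_1$ has finite index in $\Z^n$.

In the Haar case, the invariant probability measures on $\G\backslash S$ and on
$S/\Lambda$ induced by $\Phi$ are absolutely continuous. Their densities are invariant
under the unbounded groups $\Lambda$ and $\G$, respectively, so they are constant by the
Howe--Moore theorem. Thus $\G$ and $\Lambda$ are lattices, and they have finite index in
$\SL(n,\Z)$ and $\SL(N_1)$, respectively.

In either case, after a linear change of coordinates, $N_1$ has finite index in $\Z^n$ and
$\Lambda$ is commensurable with $\G$. This proves (i), with $\G_1=\G\cap\Lambda$ and
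$H_1=\rho^{-1}(\G_1)$.

The classification stated after Theorem follows by taking $H$ to be the second semidirect
product. Indeed, $F$ is then trivial, and both $N_1$ and $H_1\cap\Z^d$ have finite index
in the amenable radical of $H_1$. So $\Q^n$ and $\Q^d$ are isomorphic as $H_1$-modules.
The converse is clear.

\step{Step 4: splitting}
If $\G$ is virtually free, we shrink $\G_1$ to a free subgroup of finite index. The
extension then splits, and (ii) follows.

It remains to treat the case where $n\ge3$ and $\G$ has finite index in $\SL(n,\Z)$. Here
$T$ satisfies \eqref{e6} in full. So the translation $K$ is defined on the finite measure
space obtained from $\Omega^3$ by dividing out $H$ and the last two copies of $G$, and its
law is a $\G$-invariant measure on $V$. By (B), $K=1$. The argument which gave \eqref{e7}
now gives a homomorphism $\hat\rho\colon H\to\Aff(V)$ and a map
$\hat\Phi\colon\Omega\to\Aff(V)$, with linear parts $\rho$ and $\Phi$, such that
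$\hat\Phi(gh\omega)=g\hat\Phi(\omega)\hat\rho(h)^{-1}$. On $H_0$, this says that
$\beta-\hat\rho$ is a coboundary, whence $\hat\rho|_{H_0}=q$. Therefore $H_1/F$ embeds in
$V\rtimes\G_1$, with translation subgroup $N_1$.

A $\Q$-linear retraction $\R\to\Q$, applied to each coordinate, defines a homomorphism
$V\rtimes\G_1\to\Q^n\rtimes\G_1$ which is injective on $H_1/F$. As this group is finitely
generated, its image lies in $(j^{-1}\Z^n)\rtimes\G_1\cong\Z^n\rtimes\G_1$ for some $j$,
and it has finite index there. Hence $H$ is virtually isomorphic to $G$.
\hspace*{\fill}$\Box$

\end{document}
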